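\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\double}[3]{{#1}{\backslash}{#2}{/}{#3}}
\newcommand{\quo}{/\!\!/}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\define}[1]{\textbf{#1}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{innerproof}[theorem]{Proof}
\newenvironment{proofof}[1]{\begin{innerproof}[#1]}{\qed\end{innerproof}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Closedness of Generic Double Cosets\\ in Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be reductive subgroups of a connected reductive group $G$. In characteristic zero, Luna proved that almost all double cosets $XgY$ are closed. We prove this in every characteristic, with no condition on $X$ or $Y$. It follows that $\double XGY$ is finite, or contains a dense double coset, only when $G=XY$. We then compute the dimension, a maximal torus and the Weyl group of a generic intersection $X\cap gYg^{-1}$, and show that stability of an action passes to reductive subgroups. Finally, we show that Luna's general criterion for stability holds exactly when the characteristic is not $2$. The main idea is to replace \'etale slices, which need not exist, by \'etale cohomology.
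\end{abstract}

\section{Introduction}

We work with linear algebraic groups over an algebraically closed field $\Bbbk$ of characteristic $p\ge0$. Subgroups are closed, and reductive groups need not be connected. The double coset problem asks for which subgroups $X$ and $Y$ of a group $G$ the collection $\double XGY$ is finite. This paper treats the case where all three groups are reductive. Here the problem is governed by a more basic question: is a generic double coset closed? (A statement holds for \define{generic} $g$ if it holds on a dense open set.) Luna \cite{luna} showed in 1972 that the answer is yes when $p=0$. To our knowledge the question has remained open for $p>0$.

We give the results first, and compare them with earlier work in section \ref{sec_history}. Write ${}^gY$ for $gYg^{-1}$.

\begin{theorem}[Closed Double Cosets]\label{thm_main}
Let $G$ be a connected reductive group in any characteristic, and let $X$ and $Y$ be reductive subgroups. For generic $g\in G$ the double coset $XgY$ is closed and the group $X\cap{}^gY$ is reductive.
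\end{theorem}

The first consequence settles the density question studied by Brundan \cite{brundan1,brundan2,brundan3}. It uses no classification of subgroups.

\begin{cor}\label{cor_density}
For $G$, $X$ and $Y$ as above, the following are equivalent:
\begin{enumerate}
\item $\double XGY$ is finite.
\item Some double coset $XgY$ is dense in $G$.
\item Every regular function on $G$ which is constant on double cosets is constant.
\item $G=XY$.
\end{enumerate}
\end{cor}

\begin{remark}
The corollary contains the Lang--Steinberg Theorem. Let $\sigma$ be an endomorphism of $G$ with finitely many fixed points. In $G\times G$ let $X$ be the diagonal and $Y$ the graph of $\sigma$. Then $XY$ is dense by dimension. So $XY=G\times G$, which says that $g\mapsto g\sigma(g)^{-1}$ is surjective.
\end{remark}

\paragraph{The generic intersection.}
If $S$ is a torus in a group $K$ we write $K_S$ for its centralizer. For a torus $S\le X\cap Y$ put
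$$\delta(S)=\dim S+\dim G_S-\dim X_S-\dim Y_S .$$
This expression is modelled on Duckworth's Dimension Criterion \cite{duckworth}, where $Y$ is parabolic. For reductive $Y$, Theorem \ref{thm_main} allows us to read the structure of the generic intersection from it.

\begin{theorem}[Generic Intersection]\label{thm_intersection}
Let $G$, $X$ and $Y$ be connected and reductive. Replace $Y$ by a conjugate so that the rank of $X\cap Y$ is as large as possible, and let $T$ be a maximal torus of $X\cap Y$. Choose a subtorus $S\le T$ for which $\delta(S)$ is greatest, and put $d=\delta(S)$.
\begin{enumerate}
\item A generic double coset has codimension $d$ in $G$.
\item A generic double coset has a representative $g\in G_S$ such that $S$ is a maximal torus of $M=X\cap{}^gY$ and, for every subtorus $R\le S$,
$$\dim M_R=\dim X_R+\dim Y_R-\dim G_R+d .$$
\end{enumerate}
\end{theorem}

Taking $R$ of codimension one in $S$ gives the root hyperplanes of the reductive group $M^\circ$, and so its Weyl group. We also see that $G=XY$ if and only if $d=0$, and that the generic intersection is finite if and only if $d=\delta(1)$. Unipotent elements play no part in these calculations.

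\paragraph{Stable actions.}
An action of a reductive group on an affine variety is \define{stable} if the union of the closed orbits is dense. Generic orbits are then closed and generic stabilizers are reductive. Recall that a subgroup of $G$ is \define{$G$-completely reducible} if it lies in a Levi factor of each parabolic subgroup containing it.

\begin{theorem}\label{thm_stable}
The following hold in every characteristic.
\begin{enumerate}
\item If a reductive group acts stably on an affine variety, then so does each of its reductive subgroups.
\item If a reductive group acts linearly on $V$ and preserves a quadratic form with non-degenerate polar form, then the action is stable. In particular $W\oplus W^*$ is stable for every module $W$.
\item Let $H_1,\dots,H_n$ be $G$-completely reducible subgroups of a connected reductive group $G$. For generic $(g_1,\dots,g_n)\in G^n$, the closed subgroup generated by ${}^{g_1}H_1,\dots,{}^{g_n}H_n$ is $G$-completely reducible.
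\end{enumerate}
\end{theorem}

Luna deduced his double coset theorem from a criterion involving tangent spaces. By a separate argument we extend this criterion to odd characteristic.

\begin{theorem}\label{thm_tangent}
Suppose $p\ne2$. Let a reductive group $K$ act on a smooth affine variety $\Omega$. Suppose that whenever the orbit $Kv$ is closed, the stabilizer of $v$ preserves a non-degenerate symmetric bilinear form on $T_v\Omega$. Then the action is stable.
\end{theorem}

This is false for $p=2$, as one sees from $\SL_2$ acting on $\Bbbk^2$. Theorem \ref{thm_main} has no such exception because it holds for a global reason. The variety $G$ has non-zero cohomology in degree $\dim G$, while no proper closed subvariety does. It therefore suffices to prove the following.

\begin{theorem}[Reduction to Closed Orbits]\label{thm_retraction}
Let a reductive group $K$ act on an affine variety $\Omega$, and let $Z$ be a closed $K$-invariant subset containing every closed orbit. For each prime $\ell\ne p$, the restriction map $H^*(\Omega,\Z/\ell)\to H^*(Z,\Z/\ell)$ in \'etale cohomology is an isomorphism.
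\end{theorem}

\section{History of the Question}\label{sec_history}

\paragraph{Characteristic zero.}
When $p=0$, Theorems \ref{thm_main}, \ref{thm_stable}(ii) and \ref{thm_tangent} are due to Luna \cite{luna}, and Theorem \ref{thm_stable}(i) is due to Vinberg \cite{vinberg}. Theorem \ref{thm_intersection} is an analogue of the algorithm of Hsiang and Hsiang \cite{hsiang}, which finds the connected principal isotropy group of a compact group action from weights and roots.

The argument in characteristic zero studies a slice to a closed orbit. It requires separable orbit maps and completely reducible stabilizer representations, and both can fail when $p>0$. Some of its conclusions fail as well. Guralnick and Lawther \cite[Theorem 1]{GL} show that when $p=2$ the group $X=B_3$ has no generic conjugacy class of stabilizers on the $4$-spaces of its spin module. The non-degenerate $4$-spaces form a dense open set $\SO_8/Y$ with $Y$ reductive. So in Theorem \ref{thm_main} one cannot add that the generic intersections are conjugate in $X$.

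\paragraph{Dense double cosets.}
The program described by Seitz \cite{seitz} and Duckworth \cite{duckworth} begins with the cases where each subgroup is reductive or parabolic. The mixed case is the subject of \cite{duckworth}, and we do not treat it here. The case of two reductive subgroups was taken up by Brundan.

\begin{theorem}[Brundan \cite{brundan1,brundan2,brundan3}]
Let $G$ be connected and reductive. Suppose that each of $X$ and $Y$ is a Levi factor or a reductive maximal connected subgroup. If there is a dense double coset then $G=XY$.
\end{theorem}

The proof goes through the lists of maximal subgroups of the simple groups. In \cite{brundan3} the conclusion is extended to all reductive subgroups satisfying a technical condition. Corollary \ref{cor_density} removes that condition. For simple $G$ the factorizations themselves are described by Liebeck, Saxl and Seitz \cite{LSS}.

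\paragraph{Closed double cosets.}
Brundan's theorem gives no information about generic double cosets unless one of them is dense. The closest result that we know to Theorem \ref{thm_main} is the following.

\begin{theorem}[{Bate, Geranios, Martin \cite[Theorem 9.1]{BGM}}]
For $G$, $X$ and $Y$ as in Theorem \ref{thm_main}, generic double cosets are closed if and only if $X\cap{}^gY$ is reductive for generic $g$.
\end{theorem}

Our theorem says that these equivalent conditions always hold.

\paragraph{Sources of the method.}
Over the complex numbers, Theorem \ref{thm_retraction} follows from Neeman's deformation retraction onto the Kempf--Ness set \cite{neeman}, and the top cohomology class of $G$ is that of a compact real form. In place of Neeman's gradient flow we use the optimal cocharacters of Kempf \cite{kempf}. The resulting filtration is a relative version of Hesselink's stratification of the nullcone \cite{hesselink}. The use of such stratifications to compute cohomology is familiar from Kirwan \cite{kirwan}.

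\paragraph{Outline of the paper.}
Section \ref{sec_prelim} collects facts from invariant theory. Section \ref{sec_retraction} proves Theorem \ref{thm_retraction}, and section \ref{sec_main} deduces Theorem \ref{thm_main}, Corollary \ref{cor_density} and Theorem \ref{thm_stable}. Sections \ref{sec_intersection} and \ref{sec_tangent} prove Theorems \ref{thm_intersection} and \ref{thm_tangent}.

\section{Preliminaries}\label{sec_prelim}

The results in this section are standard, or follow quickly from standard results. Let $K$ be a reductive group acting on an affine variety $\Omega$.

\paragraph{Conventions.}
We write $K_v$ for the stabilizer of $v\in\Omega$ and $\Omega^S$ for the fixed points of $S$. Stabilizers, intersections and fixed point sets carry their reduced structures. The map $K/K_v\to Kv$ is finite and is a homeomorphism, though it may be inseparable. The orbit $Kv$ is closed if and only if $K^\circ v$ is closed. We may embed $\Omega$ as a closed invariant subset of a $K$-module. For connected $K$, the parabolic subgroup defined by a cocharacter $\lambda$ is denoted by $P_\lambda$.

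Let $\pi:\Omega\to\Omega\quo K$ be the quotient defined by the invariant functions. It is surjective and takes disjoint closed invariant sets to disjoint closed sets. Each fibre contains exactly one closed orbit. See \cite[Theorem 3.5]{newstead}. If $\Omega$ is irreducible, call $v$ a \define{stable point} if its orbit is closed and has the greatest dimension of any orbit.

\begin{lemma}\label{lem_stable}
\begin{enumerate}
\item If $Kv$ is closed then $K_v$ is reductive.
\item Let $\Omega$ be irreducible. The stable points form an open set, which is non-empty if and only if the action is stable. If $v$ is a stable point then $Kv$ is a fibre of $\pi$, and $\dim\Omega\quo K=\dim\Omega-\dim Kv$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because $K/K_v$ is affine if and only if $K_v$ is reductive \cite{richardson}.

Part (ii). Let $D$ be the proper closed set of points whose orbits are not of greatest dimension. If $\pi(v)\notin\pi(D)$, then all orbits in the fibre through $v$ have the same dimension. They are therefore closed, so there is only one. Conversely, if $v$ is a stable point then $Kv$ and $D$ are disjoint closed sets, so $\pi(v)\notin\pi(D)$. Thus the set of stable points is the complement of $\pi^{-1}\pi(D)$, and the assertions follow.
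\end{proof}

For the rest of this section $K$ is connected. Fix a conjugation invariant length $\|\lambda\|$ on cocharacters, coming from a positive definite integral form invariant under the Weyl group. Let $Z\subseteq\Omega$ be closed and invariant. Choose an equivariant morphism $f$ from $\Omega$ to a $K$-module $W$ whose coordinates generate the ideal of $Z$. If $v\notin Z$ and $\lim_{t\to0}\lambda(t)v$ exists, let $a(v,\lambda)$ be the least weight of $\lambda$ occurring in $f(v)$. The limit lies in $Z$ if and only if $a(v,\lambda)>0$.

\begin{theorem}[{Kempf \cite[3.4, 3.5]{kempf}}]\label{thm_kempf}
Suppose that $v\notin Z$ and that the closure of $Kv$ meets $Z$. Among the non-trivial $\lambda$ for which $\lim_{t\to0}\lambda(t)v$ exists, the ratio $a(v,\lambda)/\|\lambda\|$ attains a positive maximum $\mu(v)$. Call $\lambda$ \define{optimal} for $v$ if it attains this maximum. All optimal cocharacters define the same parabolic subgroup $P(v)$. This subgroup contains $K_v$, and each of its maximal tori contains an optimal cocharacter.
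\end{theorem}

The next two lemmas are needed only in sections \ref{sec_intersection} and \ref{sec_tangent}.

\begin{lemma}\label{lem_tori}
Let $S\le K$ be a torus and let $v\in\Omega^S$.
\begin{enumerate}
\item The orbit $K_Sv$ is open and closed in $(Kv)^S$.
\item The orbit $Kv$ is closed if and only if $K_Sv$ is closed.
\item If $C$ is an irreducible component of $\Omega^S$, then $\pi(C)$ is closed and has the same dimension as $C\quo K_S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i). We may replace $Kv$ by $O=K/K_v$. For $w\in O^S$ the map $\Lie K\to T_wO$ is surjective. Taking fixed points, $\Lie K_S$ maps onto $(T_wO)^S$, which contains $T_w(O^S)$. So every $K_S$-orbit in $O^S$ is open, and hence also closed.

Part (ii). One direction follows from (i). If $Kv$ is not closed, apply Theorem \ref{thm_kempf} with $Z=\overline{Kv}-Kv$. Since $S\le P(v)$, some optimal cocharacter commutes with $S$. Its limit lies in the closure of $K_Sv$ but not in $Kv$.

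Part (iii). The maps
$$C\quo K_S\to\Omega^S\quo K_S\to\Omega^S\quo N_K(S)\to\Omega\quo K$$
are all finite. The first is induced by a closed embedding (see \cite[section 2.2]{BGM}) and the second is a quotient by a finite group. For the third, \cite[Theorem 1.1]{BGM} states that $\Omega^H\quo N_K(H)\to\Omega\quo K$ is finite for every $K$-completely reducible subgroup $H$, and a torus is such a subgroup.
\end{proof}

\begin{lemma}\label{lem_generic_torus}
Let $\Omega$ be irreducible. There exist a torus $S\le K$, an irreducible component $C$ of $\Omega^S$ and a dense open $K_S$-invariant subset $C^\circ\subseteq C$ such that:
\begin{enumerate}
\item $\pi(C)=\Omega\quo K$.
\item For $v\in C^\circ$ the orbit $Kv$ is closed and $S$ is a maximal torus of $K_v$.
\item $\dim C=\dim\Omega\quo K+\dim K_S-\dim S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a maximal torus $T$ of $K$. By embedding $\Omega$ in a module we see that only finitely many tori occur as $(T_v)^\circ$. Every closed orbit contains a point $v$ for which $(T_v)^\circ$ is a maximal torus of $K_v$. Since $\Omega\quo K$ is irreducible, there is a single pair $(S,C)$ such that the points of $C$ having the two properties in (ii) have dense image in $\Omega\quo K$. Lemma \ref{lem_tori}(iii) now gives (i).

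Let $v$ be one of these points. Since $K_v$ is reductive, the centralizer of $S$ in $K_v$ has identity component $S$. So $K_Sv$ is closed of dimension $\dim K_S-\dim S$, which is the greatest possible for an orbit in $C$. Let $C^\circ$ be the set of stable points for $K_S$ acting on $C$. Then (ii) and (iii) follow from Lemmas \ref{lem_stable} and \ref{lem_tori}.
\end{proof}

\section{Reduction to closed orbits}\label{sec_retraction}

\paragraph{Strategy and conventions.}
We will pass from $Z$ to $\Omega$ in finitely many steps, none of which changes the cohomology. At each step the new points are swept out, by a proper map, from a set which contracts under one cocharacter. This map may be inseparable, but \'etale cohomology does not detect that.

Fix a prime $\ell\ne p$, put $\Lambda=\Z/\ell$, and write $H^*(A)$ for the \'etale cohomology of a variety $A$ with coefficients in $\Lambda$. We use the Mayer--Vietoris sequence, the Leray spectral sequence, the proper and smooth base change theorems \cite[VI.2, VI.4]{milne}, and the following two facts.
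\begin{itemize}
\item \emph{Homotopy invariance} \cite[VI.4.20]{milne}. The map $H^*(A)\to H^*(\A^1\times A)$ is bijective. Hence the restrictions to $0$ and $1$ of a morphism $\A^1\times A\to B$ induce the same map on cohomology.
\item \emph{Artin vanishing} \cite[VI.7.2]{milne}. If $A$ is affine then $H^i(A)=0$ for $i>\dim A$.
\end{itemize}
Call the inclusion of a closed subset $A'\subseteq A$ an \define{equivalence} if $H^*(A)\to H^*(A')$ is bijective.

\begin{lemma}\label{lem_excision}
Let $\varphi:E\to A$ be proper, let $A'\subseteq A$ be closed and put $E'=\varphi^{-1}(A')$. Suppose each point of $A-A'$ has exactly one preimage. If $E'\subseteq E$ is an equivalence then so is $A'\subseteq A$.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the extension by zero to $A$ of the constant sheaf $\Lambda$ on $A-A'$. The long exact sequence shows that $A'\subseteq A$ is an equivalence if and only if $H^*(A,\mathcal F)=0$. Likewise $E'\subseteq E$ is an equivalence if and only if $H^*(E,\varphi^*\mathcal F)=0$.

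By proper base change, the stalk of $R\varphi_*\varphi^*\mathcal F$ at a point of $A$ is the cohomology of the fibre with coefficients in $\varphi^*\mathcal F$. This is zero over $A'$, and is $\Lambda$ in degree zero elsewhere. So the map $\mathcal F\to R\varphi_*\varphi^*\mathcal F$ of constructible complexes is an isomorphism at every closed point, and hence is an isomorphism. Thus $H^*(A,\mathcal F)=H^*(E,\varphi^*\mathcal F)$.
\end{proof}

Let $K$ be connected and reductive, acting on the affine variety $\Omega$. If $P$ is parabolic and $A\subseteq\Omega$ is closed and $P$-invariant, put
$$K\times^PA=\{(gP,v)\in K/P\times\Omega\ \mid\ g^{-1}v\in A\}.$$
This is closed in $K/P\times\Omega$. Its projection to $\Omega$ is therefore proper, and the image $KA$ is closed.

\begin{lemma}\label{lem_contraction}
Let $P=P_\lambda$ and let $A'\subseteq A$ be closed $P$-invariant subsets of $\Omega$. Suppose that $\lim_{t\to0}\lambda(t)v$ exists and lies in $A'$ for every $v\in A$. Then $K\times^PA'\subseteq K\times^PA$ is an equivalence.
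\end{lemma}

\begin{proof}
Embed $\Omega$ in a module. Then $A$ lies in the sum of the non-negative weight spaces of $\lambda$, so $(t,v)\mapsto\lambda(t)v$ extends to a morphism $h:\A^1\times A\to A$. This takes both $\A^1\times A'$ and $\{0\}\times A$ into $A'$. So $h(0,\cdot):A\to A'$ is a homotopy inverse of the inclusion. By homotopy invariance, $U\times A'\subseteq U\times A$ is an equivalence for every variety $U$.

Cover $K/P$ by finitely many open sets over which $K\to K/P$ has a section. Over any open subset $U$ of one of these, the inclusion in the lemma is isomorphic to $U\times A'\subseteq U\times A$. The result follows from the Mayer--Vietoris sequence and the five lemma, by induction on the number of open sets.
\end{proof}

\begin{proofof}{Proof of Theorem \ref{thm_retraction}}
Closed $K^\circ$-orbits lie in closed $K$-orbits, so we may assume that $K$ is connected. Embed $\Omega$ in a module $V$ and take $f:\Omega\to W$ as in section \ref{sec_prelim}. Every orbit closure contains a closed orbit and so meets $Z$. Thus Theorem \ref{thm_kempf} applies to every $v\in\Omega-Z$.

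\emph{Step 1: finitely many cocharacters suffice.}
Fix a maximal torus $T$ of $K$. Each point of $\Omega-Z$ is conjugate to a point $v$ with an optimal cocharacter in $T$. Sort such points $v$ into finitely many classes, according to the set of $T$-weights occurring in $v$ and the set occurring in $f(v)$. For a cocharacter $\lambda$ of $T$, the existence of $\lim_{t\to0}\lambda(t)v$ and the value $a(v,\lambda)$ depend only on the class of $v$. So a cocharacter of $T$ which is optimal for one member of a class is optimal for all.

We obtain cocharacters $\lambda_1,\dots,\lambda_m$ and positive integers $n_1,\dots,n_m$ with the following property. Each point of $\Omega-Z$ has a conjugate $v$ such that, for some $i$, the cocharacter $\lambda_i$ is optimal for $v$ and $a(v,\lambda_i)=n_i$. Put $\mu_i=n_i/\|\lambda_i\|$ and choose the numbering so that $\mu_1\ge\dots\ge\mu_m$.

\emph{Step 2: the filtration.}
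Let $P_i=P_{\lambda_i}$. Let $A_i$ be the set of $v\in\Omega$ such that all $\lambda_i$-weights occurring in $v$ are non-negative, and all those occurring in $f(v)$ are at least $n_i$. This set is closed and $P_i$-invariant. Put
$$Z_i=Z\cup KA_1\cup\dots\cup KA_i .$$
The $Z_i$ are closed and $K$-invariant, with $Z_0=Z$ and $Z_m=\Omega$. It suffices to prove that each $Z_{i-1}\subseteq Z_i$ is an equivalence.

\emph{Step 3: if $v\in A_i-Z_{i-1}$ then $P(v)=P_i$.}
By Step 1 there is an index $j$ with $v\in KA_j$ and $\mu(v)=\mu_j$. Since $v\notin Z_{i-1}$ we have $j\ge i$. Therefore
$$\mu(v)=\mu_j\le\mu_i\le a(v,\lambda_i)/\|\lambda_i\| ,$$
and $\lambda_i$ is optimal for $v$.

\emph{Step 4: conclusion.}
Consider the proper map $\varphi:K\times^{P_i}A_i\to Z_i$. The fibre over $v\in Z_i-Z_{i-1}$ is the non-empty set of cosets $gP_i$ with $g^{-1}v\in A_i$. By Step 3 each such coset satisfies ${}^gP_i=P(v)$. A parabolic subgroup is its own normalizer, so the fibre is one point.

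The preimage of $Z_{i-1}$ is $K\times^{P_i}A_i'$, where $A_i'=A_i\cap Z_{i-1}$. For $v\in A_i$ the limit $\lim_{t\to0}\lambda_i(t)v$ exists and lies in $A_i$. It also lies in $Z$, because $n_i>0$. So Lemma \ref{lem_contraction} shows that $K\times^{P_i}A_i'\subseteq K\times^{P_i}A_i$ is an equivalence. By Lemma \ref{lem_excision}, so is $Z_{i-1}\subseteq Z_i$.
\end{proofof}

\begin{cor}\label{cor_top}
Let $\Omega$ be an irreducible affine variety of dimension $n$ with $H^n(\Omega)\ne0$. Then every action of a reductive group on $\Omega$ is stable.
\end{cor}

\begin{proof}
Let $Z$ be the closure of the union of the closed orbits. Then $H^n(Z)\ne0$ by Theorem \ref{thm_retraction}. Artin vanishing gives $\dim Z\ge n$, so $Z=\Omega$.
\end{proof}

\section{Proof of Theorems \ref{thm_main} and \ref{thm_stable}}\label{sec_main}

The following fact is well known.

\begin{lemma}\label{lem_top}
If $G$ is connected and reductive then $H^{\dim G}(G)\ne0$.
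\end{lemma}

\begin{proof}
Let $B$ be a Borel subgroup, $r$ the rank of $G$ and $N=\dim G/B$, so that $\dim G=2N+r$. As a variety $B$ is $(\Bbbk^*)^r\times\A^N$. So $H^r(B)\cong\Lambda$ and $H^j(B)=0$ for $j>r$.

The map $q:G\to G/B$ is locally trivial in the Zariski topology. By smooth base change, $R^jq_*\Lambda$ is Zariski locally constant with stalk $H^j(B)$. It is constant because $G/B$ is irreducible. Thus the terms $E_2^{ij}$ of the Leray spectral sequence vanish if $i>2N$ or $j>r$. Since $G/B$ is smooth and projective, $E_2^{2N,r}\cong H^{2N}(G/B)\cong\Lambda$. No non-zero differential can enter or leave this term.
\end{proof}

\begin{proofof}{Proof of Theorem \ref{thm_main}}
Let $X\times Y$ act on $G$ by $(x,y)\cdot g=xgy^{-1}$. The orbits are the double cosets, and the stabilizer of $g$ is isomorphic to $X\cap{}^gY$. The action is stable by Corollary \ref{cor_top} and Lemma \ref{lem_top}. Now apply Lemma \ref{lem_stable}.
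\end{proofof}

\begin{proofof}{Proof of Corollary \ref{cor_density}}
The implications (iv) $\Rightarrow$ (i) $\Rightarrow$ (ii) $\Rightarrow$ (iii) are clear. If (iii) holds then there is only one closed double coset. By Theorem \ref{thm_main} it is dense, so it equals $G$.
\end{proofof}

\begin{proofof}{Proof of Theorem \ref{thm_stable}}
Part (i). Let $G$ act stably on $\Omega$ and let $X\le G$ be reductive. We may assume both groups are connected. If $Gv$ is closed then $G_v$ is reductive, and $Gv$ is equivariantly homeomorphic to $G/G_v$. By Theorem \ref{thm_main} the closed $X$-orbits in $Gv$ have dense union in $Gv$. These orbits are closed in $\Omega$, and the closed $G$-orbits have dense union in $\Omega$.

Part (ii). Let $Q$ be the form. By Witt's theorem, each closed set $\{v\mid Q(v)=c\}$ with $c\ne0$ is a single orbit of the orthogonal group. So the orthogonal group acts stably, and we apply (i). On $W\oplus W^*$ use $Q(w,\xi)=\xi(w)$.

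Part (iii). Fix an embedding $G\le\GL_m$. We use the following criterion \cite[Theorem 5.8]{BMRT}. If a tuple $\mathbf h$ of elements of $H$ generates the matrix algebra spanned by $H$, then $H$ is $G$-completely reducible if and only if the orbit of $\mathbf h$ under simultaneous conjugation is closed.

Choose such a tuple $\mathbf h_i$ for each $H_i$. Then $\Omega=\prod_i G\cdot\mathbf h_i$ is closed in a power of $G$, and $G^n$ acts transitively on it. By (i) the diagonal subgroup acts stably. So the $G$-orbit of $(g_1\cdot\mathbf h_1,\dots,g_n\cdot\mathbf h_n)$ is closed for generic $(g_1,\dots,g_n)$. This tuple generates the algebra spanned by the closed subgroup generated by the ${}^{g_i}H_i$, and the criterion applies again.
\end{proofof}

\section{Proof of Theorem \ref{thm_intersection}}\label{sec_intersection}

In this section $G$, $X$, $Y$ and $T$ are as in Theorem \ref{thm_intersection}. Let $X$ act on the affine variety $\Omega=G/Y$, with base point $o$ and quotient map $\pi$. Put $e=\dim\Omega\quo X$. By Theorem \ref{thm_main} and Lemma \ref{lem_stable}, a generic double coset has codimension $e$.

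For any subtorus $S\le T$ put $\Omega_S=G_So$. By Lemma \ref{lem_tori}(i) this is the unique irreducible component of $\Omega^S$ through $o$, and
$$\delta(S)=\dim\Omega_S-\dim X_S+\dim S .$$
Theorem \ref{thm_main}, applied in $G_S$, shows that $X_S$ acts stably on $\Omega_S$. If $v$ is a stable point for this action, then Lemmas \ref{lem_stable} and \ref{lem_tori}(iii) give
\begin{equation}\label{eq_delta}
\dim\pi(\Omega_S)=\delta(S)+\dim\bigl((X_v)_S/S\bigr).
\end{equation}
In particular $\delta(S)\le e$.

\begin{lemma}\label{lem_attained}
There is a subtorus $S\le T$ with $\delta(S)=e$.
\end{lemma}

\begin{proof}
We first show that $Xo$ is closed. Let $X_Tw$ be a closed orbit in the closure of $X_To$. By Lemma \ref{lem_tori}(ii) the orbit $Xw$ is closed, so $X_w$ is reductive. By the choice of $Y$, the torus $T$ is maximal in $X_w$. Hence
$$\dim X_Tw=\dim X_T-\dim T\ge\dim X_To .$$
So $X_To=X_Tw$, and $Xo$ is closed.

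Now take $S$ and $C$ from Lemma \ref{lem_generic_torus}. The set $C\cap\pi^{-1}\pi(o)$ is non-empty, closed and $X_S$-invariant, so it contains a closed $X_S$-orbit. By Lemma \ref{lem_tori}(ii) this lies in a closed $X$-orbit, which must be $Xo$. Conjugating $(S,C)$ by an element of $X$, we may assume $o\in C$, so that $S\le X\cap Y$. Conjugating by an element of $X\cap Y$, we may assume $S\le T$. Then $C=\Omega_S$, and Lemma \ref{lem_generic_torus}(iii) says that $\delta(S)=e$.
\end{proof}

\begin{proofof}{Proof of Theorem \ref{thm_intersection}}
We have shown that $d=e$, which is (i).

Let $\delta(S)=d$. By (\ref{eq_delta}), the set $\Omega_S$ meets every fibre of $\pi$, and $S$ is a maximal torus of $X_v$ whenever $v$ is a stable point for $X_S$ on $\Omega_S$. Let $U$ be the set of such $v$ which are also stable points for $X$ on $\Omega$. The latter points form a non-empty open union of fibres of $\pi$, so $U$ is dense and open in $\Omega_S$. Therefore $XU=\pi^{-1}\pi(U)$ contains a dense open subset of $\Omega$. So a generic double coset has a representative $g\in G_S$ with $v=go\in U$. For this representative $M=X_v$.

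Let $R\le S$ be a subtorus. Then $\Omega_R\supseteq\Omega_S$, so $\pi:\Omega_R\to\Omega\quo X$ is surjective. Its fibre through $v$ is $Xv\cap\Omega_R$, and $X_Rv$ is a component of this fibre by Lemma \ref{lem_tori}(i). Hence $\dim X_Rv\ge\dim\Omega_R-d$. The reverse inequality holds because a generic fibre has dimension $\dim\Omega_R-d$ and contains an $X_R$-orbit of greatest dimension. Thus
$$\dim X_R-\dim M_R=\dim G_R-\dim Y_R-d ,$$
which proves (ii).
\end{proofof}

\begin{remark}
As an illustration we recover a factorization from \cite{LSS} which has no counterpart in characteristic zero. Let $p=3$ and let $V$ be the $25$-dimensional module for $X=F_4$. Its weights are zero and the short roots, each with multiplicity one. Let $G=\SO(V)$ and let $Y=\SO_{24}$ be the stabilizer of a non-zero vector of weight zero. Then $T$ is a maximal torus of $X$.

For $S\le T$ we have $\dim\Omega_S=\dim V^S-1$, which is the number of short roots trivial on $S$. This is at most $\dim X_S-\dim S$. So $\delta(S)\le0=\delta(T)$, and $G=XY$. Part (ii) of the theorem shows that the root hyperplanes of $(X\cap Y)^\circ$ are those of the long roots, so this group has type $D_4$.
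\end{remark}

\section{Proof of Theorem \ref{thm_tangent}}\label{sec_tangent}

In this section $p\ne2$. We show that an action which is not stable must involve the natural module for $\SL_2$, and then exclude this by parity. We use the fact that the fixed points of a torus, or of an involution, on a smooth variety form a smooth subvariety whose tangent spaces are the fixed subspaces \cite[A.8.10]{CGP}.

If $E$ is a module for $\SL_2$, write $m(E)$ for the dimension of the subspace on which the central involution acts as $-1$.

\begin{lemma}\label{lem_parity}
The number $m(E)$ is divisible by $4$ in each of the following cases.
\begin{enumerate}
\item $E$ has an invariant non-degenerate symmetric bilinear form.
\item $E=\Lie K$, where $K$ is connected and reductive and $\SL_2$ acts through a homomorphism to $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
A homomorphism from $\SL_2$ to a connected reductive group lifts to the simply connected cover of the derived subgroup. So the image $\nu$ of the diagonal cocharacter lies in the coroot lattice of any maximal torus containing it. The involution acts as $\nu(-1)$.

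For $\SO(E)$, the elements of the coroot lattice have even sum in the standard coordinates. So $\nu$ has an even number of odd coordinates, and $m(E)$ is twice this number. For $K$, the sum $\sum_{\alpha>0}\langle\alpha,\nu\rangle$ is even. So an even number of positive roots have odd pairing with $\nu$, and $m(E)$ is twice this number.
\end{proof}

\begin{proofof}{Proof of Theorem \ref{thm_tangent}}
We may assume that $K$ is connected and $\Omega$ irreducible. Suppose the action is not stable. Put $d=\dim\Omega\quo K$ and take $S$, $C$ and $C^\circ$ from Lemma \ref{lem_generic_torus}. For $v\in C^\circ$ let $N_v=T_v\Omega/T_v(Kv)$. By Lemmas \ref{lem_tori}(i) and \ref{lem_generic_torus},
$$\dim N_v^S=\dim C-\dim K_Sv=d .$$
No orbit has dimension greater than $\dim\Omega-d$. So if $N_v=N_v^S$ then $v$ would be a stable point. Hence $S$ has a non-zero weight on every $N_v$. Only finitely many weights can occur, so some character $\chi\ne0$ is a weight of $N_v$ for a dense set of $v\in C^\circ$.

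\emph{Step 1: we may assume $\dim S=1$.}
Let $R=(\ker\chi)^\circ$. Replace $K$ by $K_R/R$, the torus $S$ by $S/R$, and $\Omega$ by the component of $\Omega^R$ containing $C$. The tangent space at $v\in C^\circ$ becomes $(T_v\Omega)^R$, on which the form is still non-degenerate. By Lemma \ref{lem_tori}, the orbit of $v$ remains closed, $N_v$ becomes $N_v^R$, and the quotient still has dimension $d$. The image of $C^\circ$ in the new quotient is dense, since it has dimension at least $d$. Parts (ii) and (iii) of Lemma \ref{lem_generic_torus} continue to hold, and $\dim N_v>d$ for a dense set of $v\in C^\circ$.

Now choose an isomorphism $\lambda:\Bbbk^*\to S$, and write
$$\dim\Omega=\dim C+2b,\qquad \dim K=\dim K_S+2u .$$
Then $u=\dim K/P_{\pm\lambda}$. For $v\in C^\circ$ the space $T_v\Omega$ is self-dual, so its parts of positive and of negative weight each have dimension $b$. Lemma \ref{lem_generic_torus}(iii) gives
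\begin{equation}\label{eq_normal}
\dim N_v=d+2(b-u)+\dim K_v-1 .
\end{equation}

\emph{Step 2: $b\le u$.}
Let $C^\pm$ be the set of $w\in\Omega$ with $\lim_{t\to0}\lambda(t)^{\pm1}w\in C^\circ$. Embed $\Omega$ in a module $V$. The points of $C^+$ with limit $v$ form the set $\Omega\cap(v+V_{>0})$, where $V_{>0}$ is the sum of the positive weight spaces. Every component of this set contains $v$, and its tangent space at $v$ has dimension at most $b$. So $\dim C^+\le\dim C+b$, and similarly for $C^-$. Since $C^\pm$ is invariant under $P_{\pm\lambda}$,
$$\dim KC^\pm\le u+\dim C+b .$$

For generic $w\in\Omega$, the closure of $Kw$ contains an orbit $Kv$ with $v\in C^\circ$. By Theorem \ref{thm_kempf}, some cocharacter has $w$ tending to a point of $Kv$. (If $w\in Kv$, take the trivial cocharacter.) After conjugating, the limit is $v$, so the cocharacter lies in $K_v$. After conjugating within $K_v$, it lies in $S$. Thus $KC^+\cup KC^-$ is dense in $\Omega$, which gives $b\le u$.

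\emph{Step 3: a two-dimensional module.}
For $v\in C^\circ$ the group $K_v$ is reductive of rank one, so it has dimension $1$ or $3$. By (\ref{eq_normal}) and Step 2, we must have $b=u$, and $\dim K_v=3$ for a dense set of $v$. By semicontinuity, $\dim K_v=3$ and $\dim N_v=d+2$ for all $v\in C^\circ$.

Let $Z$ be the closure of $KC^\circ$. Each fibre of $\pi$ contains at most one orbit of $KC^\circ$, so $\dim Z\le d+\dim Kv=\dim\Omega-2$. The smooth locus of $Z$ is $K$-invariant, so it contains some $v\in C^\circ$. Fix such a point. Then $T_vZ$ contains $T_vC+T_v(Kv)$, whose codimension in $T_v\Omega$ is $\dim N_v-\dim N_v^S=2$. These two subspaces are therefore equal. Hence $E=T_v\Omega/T_vZ$ is a two-dimensional $K_v$-module with no zero weight, and $S$ acts trivially on $T_vZ/T_v(Kv)$.

\emph{Step 4: parity.}
Choose a central isogeny $\SL_2\to K_v^\circ$ and let $z\in S$ be the image of $-1$. The module $E$ is the natural module or a Frobenius twist of it, so $z$ acts on $E$ as $-1$. By Step 3,
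$$m(T_v\Omega)=m(T_v(Kv))+2 .$$
The number $m(T_v(Kv))$ is the codimension at $v$ of the fixed points of $z$ in $Kv$. It may therefore be computed on the homeomorphic variety $K/K_v$, whose tangent space is $\Lie K/\Lie K_v$. Since $z$ is central in $K_v^\circ$, it equals $m(\Lie K)$. Thus $m(T_v\Omega)=m(\Lie K)+2$, contradicting Lemma \ref{lem_parity}.
\end{proofof}

\end{document}
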